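# On the Ranks and Tate–Shafarevich Groups of Congruent Quotients of Shimura Jacobians

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be a semistable elliptic curve over $\mathbb Q$, and let $\ell\ge5$ be a prime of good reduction for which the Galois representation on $E[\ell]$ is surjective, of conductor $M$. We study the weight two newforms of level $DM$ congruent to $E$ modulo $\ell$, where $D$ runs, in order of size, through the square-free products of level-raising primes with non-scalar Frobenius. We prove the minimalist conjecture for this family: for 100% of the $D$, all these newforms have Selmer corank zero or all have Selmer corank one, and each case occurs half of the time. If $\ell$ is ordinary, the same holds for the analytic ranks, and the attached abelian varieties satisfy the rank part of the Birch and Swinnerton-Dyer conjecture.

We deduce this from the joint limiting distribution of the local Hecke algebra and the Selmer module over it. The algebra is a random complete intersection, and the module is the cokernel of a random alternating matrix. In particular, the laws predicted by Poonen–Rains and Delaunay hold in this family at the prime $\ell$. No Riemann hypothesis is assumed.

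## 1. Introduction

In [Ha], Hamidi compared the congruence numbers and modular degrees of an elliptic curve on the two sides of the Jacquet–Langlands correspondence, building on work of Agashe, Ribet and Stein [ARS]. The comparison takes place at a maximal ideal $\mathfrak m$ of the Hecke algebra $\mathbb T^D(M)$ of a Shimura Jacobian $J^D(M)$. It gives an equality when $\mathfrak m$ is controllable, in the sense of Helm [He], at the primes dividing $D$. One would like to know what the $\mathfrak m$-part of $J^D(M)$ is for a typical $D$: how many newforms it contains, how strongly they are congruent, and what Mordell–Weil and Tate–Shafarevich groups they have. We study these questions when the residual representation is fixed and $D$ runs through all controllable discriminants.

Let $E/\mathbb Q$ be semistable, and let $\ell\ge5$ be a prime of good reduction such that the representation $\bar\rho:G_{\mathbb Q}\to \mathrm{GL}_2(\mathbb F_\ell)$ on $E[\ell]$ is surjective. By Mazur's theorem, surjectivity is automatic for $\ell\ge11$. Let $M$ be the product of the primes other than $\ell$ at which $\bar\rho$ ramifies.

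A *marked prime* is a prime $q\nmid \ell M$ with a sign $\epsilon_q=\pm1$ such that $\bar\rho(\mathrm{Fr}_q)$ is not scalar and has trace $\epsilon_q(q+1)$. The sign is determined by $q$ unless $q\equiv-1 \pmod \ell$. A *marked level* $D$ is a square-free product of marked primes. Densities refer to the ordering of the marked levels by size. All the densities below are unchanged if the parity of the number of prime factors of $D$ is prescribed.

Let $\mathcal N(D)$ be the set of weight two newforms $f$ on $\Gamma_0(DM)$, with coefficients in $\overline{\mathbb Z}_\ell$, which have residual representation $\bar\rho$ and satisfy $a_q(f)=\epsilon_q$ for $q\mid D$. This set is never empty (Proposition 2.3). Each $f$ comes with a prime $\lambda\mid\ell$ of its Hecke field. We let $A_f$ be an abelian variety attached to $f$ on which the ring of integers of that field acts, and we take coranks over the completion of this ring at $\lambda$.

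**Theorem A.** *There is a function $r(D)\in\{0,1\}$, satisfying*
$$r(D)\equiv r(1)+\#\{q\mid D:\epsilon_q=1\}\pmod 2$$
*and taking each value with density $1/2$, with the following property. For all $D$ in a set of density one, and every $f\in\mathcal N(D)$,*
$$\operatorname{corank}\mathrm{Sel}_{\lambda^\infty}(A_f/\mathbb Q)=r(D).$$
*If $E$ is ordinary at $\ell$, then for the same $D$ and $f$ the group $Ш(A_f)$ is finite, and*
$$\operatorname{ord}_{s=1}L(f,s)=r(D),\qquad \operatorname{rank}A_f(\mathbb Q)=r(D)\dim A_f .$$

The minimalist conjecture predicts that almost all newforms have the least rank allowed by their root number (see Brumer [Br]). Analytic methods give positive proportions among all newforms of large level [IS], but they do not isolate a residual representation. For $2^\infty$-Selmer groups of quadratic twists, and more generally for $\ell^\infty$-Selmer groups of twists of degree $\ell$, density one results are due to Smith [Sm]. The forms in Theorem A have trivial character and square-free level, and they are not twists of a fixed form.

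It is well known that carefully chosen level-raising primes change Selmer ranks [BD, Ho, LL]. On the statistical side, Ray [Ray] gave a lower bound of the shape $X(\log X)^{\alpha-1}$ for the number of level-raised forms whose $\ell$-Selmer rank is unchanged. Theorem A is not a statement modulo $\ell$, since the $\lambda$-torsion of the Selmer group has dimension at least two for a positive proportion of the $D$. We therefore need to control the Galois representations of all the forms in $\mathcal N(D)$ to arbitrary precision.

Let $\mathbb T_D\subset\prod_{f\in\mathcal N(D)}\overline{\mathbb Z}_\ell$ be the $\mathbb Z_\ell$-algebra generated by the Hecke operators at primes not dividing $\ell DM$. If $D$ has an even number of prime factors, this is the completion $\mathbb T^D(M)_{\mathfrak m}$ (compare [DDT, §4.2]). In Section 3 we define a $\mathbb T_D$-module $\mathcal S_D$ whose specialization at each $f$ is dual to the Selmer group of $A_f$.

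We compare the pair $(\mathbb T_D,\mathcal S_D)$ with the following model. Put
$$R^{(n)}=\mathbb Z_\ell[[x_1,\dots,x_n]]/(f_1,\dots,f_n),$$
where the $f_i$ are independent Haar random elements of the maximal ideal. Let $\mathcal S^{(n)}$ be the cokernel of a Haar random alternating $n\times n$ matrix over $R^{(n)}$. We say that random pairs $(R,\mathcal S)$ *converge* if the distribution of the isomorphism class of $(R/\mathfrak m^k,\mathcal S/\mathfrak m^k\mathcal S)$ converges for every $k$. As $n\to\infty$ with $n\equiv r\pmod 2$, the model converges to a probability measure $\mu_r$, described in Section 6.

**Theorem B.** *Let $r\in\{0,1\}$, and let $D$ be uniformly distributed among the marked levels $D\le X$ with $r(D)=r$. As $X\to\infty$, the pair $(\mathbb T_D,\mathcal S_D)$ converges to $\mu_r$.*

The alternating matrix model is that of Bhargava, Kane, Lenstra, Poonen and Rains [BKLPR]. The model for the ring is the evident nonlinear version of the Friedman–Washington model [FW]. Heuristics of Cohen–Lenstra type for deformation rings are discussed by Ray and Weston [RW]. Theorem B has the following concrete consequences.

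**Theorem C.** *Let $r\in\{0,1\}$, and take densities among the $D$ with $r(D)=r$.*

1. *For $s\equiv r \pmod 2$, the $D$ such that $\dim\mathrm{Sel}_{\lambda^\infty}(A_f)[\lambda]=s$ for every $f\in \mathcal N(D)$ have density*
$$\prod_{i\ge1}(1+\ell^{-i})^{-1}\prod_{i=1}^s\frac{\ell}{\ell^i-1}.$$
2. *The $D$ for which $\mathcal N(D)$ has exactly one element have density $\prod_{i\ge1}(1-\ell^{-i})$.*
3. *Let $G$ be a finite abelian $\ell$-group with a nondegenerate alternating pairing. Among the $D$ of part 2, those with $\mathrm{Sel}_{\lambda^\infty}(A_f)\cong(\mathbb Q_\ell/\mathbb Z_\ell)^r\oplus G$ have relative density*
$$\frac{|G|^{1-r}}{|\mathrm{Sp}(G)|}\prod_{i\ge r+1}(1-\ell^{1-2i}).$$

Parts 1 and 3 are the laws conjectured for elliptic curves by Poonen and Rains [PR] and by Delaunay [De]. In part 2, the congruence ideal of $A_f$ in $J^D(M)$ is prime to $\mathfrak m$.

**Remark 1.1.** Our densities count levels, and the residual representation is fixed. We do not prove the minimalist conjecture for the set of all newforms. We also exclude level-raising primes with scalar Frobenius. At those primes multiplicity one can fail, and the local deformation rings are singular.

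Sections 2 and 3 set up the deformation rings and the Selmer modules. In Section 4 we divide the levels into boxes, as in Smith's work, and prove two equidistribution lemmas using a theorem of Lemke Oliver and Smith.

The main step is in Section 5. We show that $\mathbb T_D$ has, on average, exactly one surjection onto any given finite local ring with residue field $\mathbb F_\ell$. The point is that a typical deformation to a fixed finite ring is still unramified at a positive proportion of the primes of $D$. These primes can be varied while the deformation stays fixed. Each further infinitesimal step then becomes a linear problem, which we treat with bilinear sums in the manner of Heath-Brown [HB].

In Section 6 we use the same primes to randomize the Selmer module, by a random walk like that of Klagsbrun, Mazur and Rubin [KMR], and we prove Theorem B. Theorems A and C are deduced in Section 7.

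## 2. Notation and Background

Let $\chi$ be the $\ell$-adic cyclotomic character. Put $V=E[\ell]$, $K=\mathbb Q(V)$ and $\Gamma=\mathrm{GL}_2(\mathbb F_\ell)$. Let $\mathfrak g=\mathrm{ad}^0\bar\rho$, and let $\mathfrak g^*=\mathfrak g(1)$ be its Cartier dual. Both are irreducible. They are not isomorphic, since the centre of $\Gamma$ acts trivially only on the first.

We write $N^\vee$ for the Pontryagin dual of $N$ and $\langle\ ,\ \rangle_v$ for local Tate pairings, and we fix a nontrivial character $\psi$ of $\mathbb F_\ell$. We use Poitou–Tate duality [Mi] and the Greenberg–Wiles formula [DDT, §2.3] freely. A *coefficient ring* is a local $\mathbb Z_\ell$-algebra of finite cardinality with residue field $\mathbb F_\ell$.

For $v\mid M$ put $\epsilon_v=a_v(E)$. If $v$ is marked or divides $M$, let $\delta_v$ be the unramified character of $G_{\mathbb Q_v}$ with $\delta_v(\mathrm{Fr}_v)=\epsilon_v$.

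**Definition 2.1.** Let $\rho$ be a deformation of $\bar\rho$ to a coefficient ring $A$, with determinant $\chi$, acting on $T=A^2$.

1. We call $\rho$ *Steinberg at $v$* if $T$ has a free direct summand $T^+$ of rank one on which $G_{\mathbb Q_v}$ acts by $\delta_v\chi$. We then put $T^-=T/T^+$.
2. For a marked level $Q$, let $\mathrm{Def}_Q(A)$ be the set of such $\rho$ which are finite flat at $\ell$, Steinberg at the primes dividing $QM$, and unramified at all other primes. Let $R_Q$ be the universal ring.
3. We call $\rho$ *full* if its traces generate $A$, or equivalently if $R_Q\to A$ is surjective.

Let $L_v\subset H^1(\mathbb Q_v,\mathfrak g)$ be the tangent space of the local condition at $v$. The conditions at $\ell$ and at $v\mid M$ are the usual minimal ones. They are liftable, and $\dim L_v-\dim H^0(\mathbb Q_v,\mathfrak g)$ equals $1$ for $v=\ell$ and $0$ for $v\mid M$ [CHT, §2.4]. For $q\not\equiv\pm1 \pmod \ell$, the following lemma is due to Ramakrishna [Ra].

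**Lemma 2.2.** *Let $q$ be marked, and put $g=\bar\rho(\mathrm{Fr}_q)$.*

1. *The Steinberg condition at $q$ is closed and liftable, and $T^+=(\rho(\mathrm{Fr}_q)-\epsilon_q)T$. An unramified $\rho$ is Steinberg if and only if $\operatorname{tr}\rho(\mathrm{Fr}_q)=\epsilon_q(q+1)$.*
2. *The map $x\mapsto \operatorname{tr}(x(\mathrm{Fr}_q)g)$ identifies $H^1_{\rm ur}(\mathbb Q_q,\mathfrak g)$ with $\mathbb F_\ell$.*
3. *Restriction to inertia maps $L_q$ isomorphically onto the line $\mathfrak n(-1)$, where $\mathfrak n=\mathrm{Hom}(V^-,V^+)\subset\mathfrak g$.*

*Proof.* Since $g$ is not scalar, $T$ is cyclic over $A[\Phi]$, where $\Phi=\rho(\mathrm{Fr}_q)$. So if $\Phi$ is killed by $P=(X-\epsilon_qq)(X-\epsilon_q)$, then $T\cong A[X]/P$, and $(\Phi-\epsilon_q)T$ is a free summand of rank one. Hence the Steinberg condition is equivalent to the equations
$$(\rho(\sigma)-\delta_q\chi(\sigma))(\Phi-\epsilon_q)=0\qquad(\sigma\in G_{\mathbb Q_q}).$$
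This gives all of part 1 except liftability. That follows because $H^1(\mathbb Q_q,A(1))=\mathbb Q_q^\times\otimes A$ is right exact in $A$.

The space $\mathfrak g/(g-1)\mathfrak g$ is a line, on which $x\mapsto\operatorname{tr}(xg)$ is nonzero. This gives part 2. The trace of Frobenius is constant on Steinberg deformations, so $L_q\cap H^1_{\rm ur}=0$. Finally, $L_q$ is the image of $H^1(\mathbb Q_q,\mathfrak n)$, and $\mathfrak n\cong\mathbb F_\ell(1)$ has a ramified class. ∎

By the Greenberg–Wiles formula, the tangent space $H^1_Q(\mathfrak g)$ of $\mathrm{Def}_Q$ and its dual Selmer group $H^1_{Q^\perp}(\mathfrak g^*)$ have the same dimension. We call it $h(Q)$.

**Proposition 2.3.** *We have $R_D\cong\mathbb T_D$. In particular $\mathcal N(D)\ne\emptyset$.*

*Proof.* The ring $R_D$ is a quotient of the deformation ring with no condition at the primes of $D$. By the theorem of Wiles and Taylor–Wiles [DDT, Theorem 3.42], that ring is a reduced Hecke algebra, finite over $\mathbb Z_\ell$. So $R_D$ is finite over $\mathbb Z_\ell$, and $R_D[1/\ell]$ is reduced.

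Moreover, $R_D$ has a presentation with $h(D)$ generators and at most $h(D)$ relations [Bö]. It is therefore flat over $\mathbb Z_\ell$, hence reduced. By local–global compatibility, its $\overline{\mathbb Z}_\ell$-points are exactly the forms in $\mathcal N(D)$. As it is generated by traces, it equals $\mathbb T_D$. ∎

For an $A$-module $N$, put $T_N=T\otimes_AN$.

**Lemma 2.4.** *Let $\rho$ be a full deformation to $A$.*

1. *For $W=V,\mathfrak g,\mathfrak g^*$, every nonzero $c\in H^1(\mathbb Q,W)$ satisfies $c(G_K)=W$.*
2. *The image of $\rho$ contains $\mathrm{SL}_2(A)$.*
3. *Let $g\in\Gamma$ be non-scalar, of trace $\epsilon(\det g+1)$. If $\sigma$ is Haar random in $\bar\rho^{-1}(g)$, then $\operatorname{tr}\rho(\sigma)=\epsilon(\chi(\sigma)+1)$ with probability $1/|\mathfrak m_A|$.*
4. *If $N$ is finite and $c\in H^1(\mathbb Q,T_N)$ is nonzero, then $c(\ker\rho)=T_{N'}$ for a nonzero submodule $N'\subset N$.*

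*Proof.* For part 1 it suffices, by irreducibility, to see that $H^1(\Gamma,W)=0$. For $V$ and $\mathfrak g^*$ this holds because the centre acts nontrivially. For $\mathfrak g$, restrict to a Borel subgroup with root $\alpha$. The first cohomology of the unipotent radical is a line on which the torus acts by $\alpha^{-2}\neq1$.

For part 2 we may assume $\mathfrak m_A^2=0$, by Boston's lemma [Bo] applied to the commutator subgroup of the image. The kernel of reduction on the image is a $\Gamma$-submodule of $(\mathfrak g\oplus\mathbb F_\ell)\otimes\mathfrak m_A$. Suppose it does not contain $\mathfrak g\otimes\mathfrak m_A$. Then it becomes scalar in some quotient $A'$ of length two. If $A'=\mathbb Z/\ell^2$, this contradicts Serre's lemma [Se, IV.3.4]. If $A'=\mathbb F_\ell[x]/x^2$, the deformation to $A'$ factors through $\Gamma$. It is then trivial by part 1, contrary to fullness.

Part 3 follows from part 2 and Lemma 2.2(2), by induction on the length of $A$.

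For part 4, the image of $\rho$ contains $-1$, so $c$ is nonzero on $\ker\rho$. The image of $\rho$ also generates the ring $M_2(A)$, so every Galois-stable subgroup of $T_N$ has the form $T_{N'}$. ∎

## 3. Selmer Modules

**Definition 3.1.** Let $\rho\in\mathrm{Def}_Q(A)$, and let $N$ be a finite $A$-module. The group $\mathrm{Sel}_Q(\rho,N)\subset H^1(\mathbb Q,T_N)$ is defined by the following local conditions $\mathcal L_v(N)$:

1. at $\ell$, the flat cohomology of the finite flat model of $T_N$;
2. at $v\mid QM$, the image of $H^1(\mathbb Q_v,T^+\otimes N)$;
3. elsewhere, the unramified classes.

We put $s(Q)=\dim\mathrm{Sel}_Q(\bar\rho,\mathbb F_\ell)$, and we let $r(Q)\in\{0,1\}$ be its parity.

The determinant identifies the Cartier dual of $T_N$ with $T_{N^\vee}$. We have $\mathcal L_v(N)^\perp=\mathcal L_v(N^\vee)$ for every $v$. At $\ell$ this is flat duality [Mi, III.1]. At $v\mid QM$ it holds because $T^+$ is its own annihilator.

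**Proposition 3.2.**

1. *There is a finite $A$-module $\mathcal S_Q(\rho)$ with $\mathrm{Sel}_Q(\rho,N)=\mathrm{Hom}_A(\mathcal S_Q(\rho),N)$ for all $N$. Its formation commutes with base change. The limit over the finite quotients of $R_D$ is a finitely generated $\mathbb T_D$-module $\mathcal S_D$.*
2. *Let $f\in\mathcal N(D)$, and let $F$ be the completion of its Hecke field at $\lambda$, with ring of integers $\mathcal O$. Then $\mathrm{Sel}_{\lambda^\infty}(A_f)=\mathrm{Hom}_{\mathbb T_D}(\mathcal S_D,F/\mathcal O)$.*
3. *The $\lambda$-torsion of this group has dimension $s(D)$, and its corank is congruent to $r(D)$ modulo $2$.*

*Proof.* (1) The functor $N\mapsto H^1(\mathbb Q_v,T_N)/\mathcal L_v(N)$ preserves injections. This is clear at unramified primes. At $v\mid QM$ the functor embeds in $H^1(\mathbb Q_v,T^-\otimes N)$, and $H^0(\mathbb Q_v,T^-\otimes N)$ is exact in $N$, being $N$ or $0$. At $\ell$ the claim is dual to the statement that $\mathcal L_\ell$ preserves surjections. That follows from Raynaud's theorem and the vanishing of the flat $H^2$ over $\mathbb Z_\ell$.

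Since also $H^0(\mathbb Q,T_N)=0$, the functor $\mathrm{Sel}_Q(\rho,-)$ is left exact. It is therefore represented by $\mathrm{Sel}_Q(\rho,A^\vee)^\vee$. Compatibility with base change follows from Yoneda's lemma.

(2) At $\ell$ the flat condition is the Kummer condition, since $A_f$ has good reduction. At $v\neq\ell$ the group $H^1(\mathbb Q_v,A_f[\lambda^\infty])$ is finite, and the Kummer condition is zero. Our condition is zero too, because it is divisible. Indeed, for $v\mid DM$ it is a quotient of the dual of the torsion-free module $H^1(\mathbb Q_v,\mathcal O(\delta_v))$.

(3) The first claim follows from part 2. The quotient of the Selmer group by its divisible part carries a nondegenerate alternating pairing [Fl], so its $\lambda$-torsion has even dimension. ∎

We next describe the effect of adding a prime at which the deformation is unramified.

**Lemma 3.3.** *Let $\rho\in\mathrm{Def}_Q(A)$ be Steinberg at a marked prime $q\nmid Q$, and let $\mathcal L_q$ be the condition at level $Qq$.*

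1. *If $\epsilon_q=-1$, then $\mathcal L_q(N)=H^1_{\rm ur}(\mathbb Q_q,T_N)$. Hence $\mathcal S_{Qq}(\rho)=\mathcal S_Q(\rho)$.*
2. *If $\epsilon_q=1$, there are classes $u_q,w_q\in H^1(\mathbb Q_q,T)$ with $\langle u_q,w_q\rangle_q=1\in A$ such that*
$$H^1(\mathbb Q_q,T_N)=Nu_q\oplus Nw_q\cong N^2,\qquad H^1_{\rm ur}=Nu_q,\qquad \mathcal L_q(N)=Nw_q .$$
3. *If $\epsilon_q=1$, then $s(Qq)=s(Q)+1$ when every class of $\mathrm{Sel}_Q(\bar\rho,\mathbb F_\ell)$ vanishes at $q$. Otherwise $s(Qq)=s(Q)-1$.*

*Proof.* If $\epsilon_q=-1$, then $T^+\otimes N$ has no ramified classes and $T^-\otimes N$ has no unramified ones. This gives part 1.

If $\epsilon_q=1$, then $T\cong A[\Phi]/(\Phi-q)(\Phi-1)$. So $H^1_{\rm ur}=T_N/(\Phi-1)T_N=T^-\otimes N$, and $H^1/H^1_{\rm ur}\cong\ker(\Phi-q)=T^+\otimes N$. The group $H^1(\mathbb Q_q,T^+\otimes N)$ maps onto the latter. Its unramified classes map to zero, since $T^+=(\Phi-1)T$. This gives the decomposition. The pairing of the two generators is a unit, by duality modulo $\mathfrak m_A$.

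For part 3, relax the condition at $q$. By Poitou–Tate duality, the image of the relaxed Selmer group in the hyperbolic plane $H^1(\mathbb Q_q,V)$ is an isotropic line. The pairing is symmetric, so this line is spanned by $w_q$ or by $u_q$. These are the two cases. ∎

In particular $r(D)$ satisfies the congruence in Theorem A.

**Proposition 3.4.** *Suppose that $s(Q)=0$, and that $\rho\in\mathrm{Def}_Q(A)$ is Steinberg at distinct marked primes $q_1,\dots,q_n\nmid Q$ of sign $1$. For each $i$ there is a unique $\kappa_i\in H^1(\mathbb Q,T)$ which satisfies the conditions of level $Q$ away from $q_i$ and has $w_{q_i}$-coordinate $1$. Let $a_{ji}$ be its $u_{q_j}$-coordinate. Then the matrix $(a_{ji})$ is alternating, and its cokernel is $\mathcal S_{Qq_1\cdots q_n}(\rho)$.*

*Proof.* By Nakayama's lemma, $\mathrm{Sel}_Q(\rho,N)=0$ for all $N$. Poitou–Tate duality then gives the existence and uniqueness of $\kappa_i$. The Selmer group of $T_N$ relaxed at all the $q_i$ consists of the classes $\sum x_i\kappa_i$ with $x_i\in N$. Such a class has level $Qq_1\cdots q_n$ exactly when $\sum_ia_{ji}x_i=0$ for all $j$. Finally, all the local conditions are isotropic, so reciprocity gives
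$$0=\sum_v\langle\kappa_i,\kappa_j\rangle_v=a_{ij}+a_{ji}.$$
This holds also for $i=j$, and $\ell$ is odd. ∎

## 4. Equidistribution

### 4.1 Known Results

We need the Chebotarev theorem in fields which vary with $D$. The following is [LS, Definition 1.8 and Theorem 1.9].

**Theorem 4.1 (Lemke Oliver–Smith).** *Fix $n$ and $\delta>0$. There are $c,C>0$ such that, for all but $O(\Delta^\delta)$ of the nontrivial Galois extensions $L/\mathbb Q$ of degree at most $n$ and discriminant $\Delta_L\le\Delta$, every faithful irreducible character $\xi$ of $\mathrm{Gal}(L/\mathbb Q)$ satisfies*
$$\Big|\sum_{p\le x}\xi(\mathrm{Fr}_p)\Big|\le x\exp(-c\sqrt{\log x})\qquad\text{for all }x\ge(\log\Delta_L)^C .$$

Fix a finite set $S_0$ of places, containing $\infty$ and the primes of $\ell M$, with the following property:

$(*)$ For $W=\mathfrak g,\mathfrak g^*$, no nonzero class in $H^1(G_{S_0},W)$ is locally trivial at all places of $S_0$.

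Such a set exists by Lemma 2.4(1) and the Chebotarev theorem. Every larger set has the same property. Put
$$t=\log\log X,\qquad Y=\exp(t^{10}),\qquad \eta=\exp(-t^2).$$

Let $\mathcal F_n$ be the set of Galois extensions of $\mathbb Q$ of degree at most $n$ which are $\ell$-extensions of $K$. Let $\xi$ be a nontrivial irreducible character of one of their Galois groups, and let $a(\xi)$ be the product of the primes outside $S_0$ at which $\xi$ ramifies. We call an integer $a\le X^2$ *$n$-bad* if $a=a(\xi)$ for some such $\xi$ with
$$\Big|\sum_{p\le x}\xi(\mathrm{Fr}_p)\Big|>xe^{-t^4}\qquad\text{for some }x\ge Y .$$

The field cut out by $\xi$ has discriminant $O_n(a(\xi)^{O_n(1)})$. By Theorem 4.1, for large $X$ there are $O_n(z^{1/2})$ bad integers up to $z$.

There are none up to $\exp(t^3)$, by the effective Chebotarev theorem [LO]. Exceptional zeros do not interfere here. By Stark [St, Theorem 3] they come from quadratic subfields, and all quadratic subfields of our fields lie in the fixed field $K$. Hence
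$$\sum_{a\ n\text{-bad}}1/a\ll_n\exp(-t^3/2).\tag{1}$$

### 4.2 Boxes

Choose a representative in each conjugacy class of $\Gamma$. The *type* of a marked prime $q$ is the pair $(g,\epsilon_q)$, where $g$ represents $\bar\rho(\mathrm{Fr}_q)$. Let $\kappa>0$ be the sum of the densities of all types. Each sign contributes $\kappa/2$.

By the Selberg–Delange method [Te, II.5], the number of marked levels up to $X$ is asymptotic to a constant times $X(\log X)^{\kappa-1}$. The same method shows that the parities of the numbers of prime factors of the two signs are jointly equidistributed. In particular, each value of $r(D)$ has density $1/2$.

Divide $(Y,\infty)$ into intervals $(Y(1+\eta)^k,Y(1+\eta)^{k+1}]$. A *box* is a set
$$\mathcal B=\{D_0q_1\cdots q_m:\ q_i\in P_i\}.$$
Here $D_0$ is a marked level with no prime factor above $Y$, and $P_i$ is the set of marked primes of a given type $(g_i,\epsilon_i)$ in a given interval. The $m$ intervals are required to be distinct. The function $r(D)$ is constant on a box. We call $\mathcal B$ *$n$-regular* if:

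1. all its elements are at most $X$;
2. $D_0$ has at most $t^{1/2}$ prime factors, $\kappa t/2\le m\le2\kappa t$, and at least $m/3$ of the $\epsilon_i$ equal $1$;
3. for each $j$, the proportion of $(D,q')\in\mathcal B\times P_j$ such that $Dq'$ has an $n$-bad divisor is at most $\eta$.

**Lemma 4.2.** *For fixed $n$, the proportion of marked levels $D\le X$ lying in an $n$-regular box tends to $1$.*

*Proof.* Let $\omega_P(D)$ count the prime factors of $D$ in a set $P$ of marked primes up to $X$. For $0<z\le2$, the mean of $z^{\omega_P(D)}$ is $O(\exp((z-1)\sum_{q\in P}1/q))$, by the standard upper bound for multiplicative functions [Te, III.3]. So almost all $D$ satisfy the counts in condition 2. An integer with so few prime factors has at most $(\log X)^{O(1)}$ markings.

There are $O(X\eta t)$ integers up to $X$ which have two prime factors in one interval or exceed $X(1+\eta)^{-2\kappa t}$. They may be discarded. The remaining levels lie in boxes satisfying conditions 1 and 2.

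For $q'\in P_j$ we have $|P_j|\gg\eta q'/\log X$, and $1/q'\le X/(Dq')$. Hence the total size of the boxes which fail only condition 3 is at most
$$\eta^{-2}X(\log X)^{O(1)}\sum_b 1/b,$$
where $b\le X^2$ runs over the integers with a bad divisor. By (1), this is $o(X/\log X)$. ∎

Lemma 4.2 remains true for some function $n(X)$ tending slowly to infinity. **From now until the end of Section 6, we fix any sequence of $n(X)$-regular boxes with $X\to\infty$ and $r(D)=r$.** It suffices to prove Theorem B along every such sequence.

We choose the $q_i\in P_i$ independently and uniformly. We also choose a Haar random place of $\overline{\mathbb Q}$ above $q_i$, among those whose Frobenius $\mathrm{Fr}_i$ satisfies $\bar\rho(\mathrm{Fr}_i)=g_i$. The prime together with this place is the *$i$-th coordinate*. We write $\mathbf E$ for expectation, and $S$ for the union of $S_0$ and the primes of $D_0$.

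A quantity is *tiny* if it is $O(e^{-Cm})$ for every $C$. It is *small* if it is $O(e^{-cm})$ for some $c>0$. Thus $e^{O(m)}\eta^{1/2}$ is tiny. Implied constants may depend on the coefficient rings under consideration.

Let $y$ denote the coordinates other than the $i$-th. A function $F(y,\sigma)$ of $y$ and $\sigma\in\bar\rho^{-1}(g_i)$ is *$i$-Frobenian* if $|F|\le1$ and each $F(y,\cdot)$ factors through a field in $\mathcal F_n$ unramified outside $S$ and the primes of $y$. Here $n$ is fixed. Integrals are taken for the Haar probability measure on $\bar\rho^{-1}(g_i)$.

**Lemma 4.3.** *If $F$ is $i$-Frobenian, then*
$$\mathbf E_y\Big|\mathbf E_iF(y,\mathrm{Fr}_i)-\int F(y,\sigma)\,d\sigma\Big|\ll_n\eta .$$

*Proof.* Averaging over the place above $q_i$ turns $F(y,\cdot)$ into a class function with the same mean. Expand it in irreducible characters. If $D/q_i$ has no bad divisor, the nontrivial characters give an error $O_n(e^{-t^4}\eta^{-1}\log X)$. The other $y$ have probability at most $\eta$. ∎

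**Lemma 4.4.** *Let $F$ be $i$-Frobenian, and let $j\ne i$. Suppose that each $F(y,\cdot)$ is orthogonal to every function which factors through a finite Galois extension unramified at $q_j$. Let $\alpha,\beta$ be bounded by $1$, with $\alpha$ not depending on the $i$-th coordinate and $\beta$ not depending on the $j$-th. Then*
$$\mathbf E[\alpha\beta F(y,\mathrm{Fr}_i)]\ll_n\eta^{1/2}.$$

*Proof.* Let $y'$ be obtained from $y$ by resampling the $j$-th coordinate. By the Cauchy–Schwarz inequality, the square of the expectation is bounded in absolute value by
$$\mathbf E_{y,y'}\big|\mathbf E_i F(y,\mathrm{Fr}_i)\overline{F(y',\mathrm{Fr}_i)}\big| .$$
If $q_j'\ne q_j$, the product has integral zero by hypothesis. The event $q_j'=q_j$ has probability $O(\eta)$. We conclude as in Lemma 4.3, using condition 3 with $n^2$ in place of $n$. ∎

## 5. Counting Deformations

For $J\subset\{1,\dots,m\}$ put $D_J=D_0\prod_{j\in J}q_j$. We write $U$ for the complement of $J$, and $U^+$ for the set of $i\in U$ with $\epsilon_i=1$. We identify indices with the corresponding primes.

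Let $\mathrm{Full}_J(A)$ be the set of full $\rho\in\mathrm{Def}_{D_J}(A)$ which ramify at every prime of $J$. It depends only on the coordinates in $J$, and it has $e^{O(m)}$ elements. A full element of $\mathrm{Def}_D(A)$ is the same as an element of $\mathrm{Full}_J(A)$, for a unique $J$, which is Steinberg at all primes of $U$. We write $\sum_\rho^J$ for the sum over these elements with $J$ given.

**Proposition 5.1.** *Let $A$ be a coefficient ring.*

1. *The expected number of full elements of $\mathrm{Def}_D(A)$ differs from $1$ by a small quantity.*
2. *There is $\gamma>0$ such that the expected number of full elements with $|U^+|<\gamma m$ is small.*

The proof is by induction on the length of $A$, and it occupies the rest of this section.

### 5.1 Exceptional Events

Adding a prime $q$ to the level raises $h$ by at most one. It can do so only if every old class vanishes at $q$. Indeed, the kernel of $H^1_{Qq}(\mathfrak g)\to L_q$ consists of the classes of $H^1_Q(\mathfrak g)$ vanishing at $q$. The same holds for $s$, by Lemma 3.3. In particular, $d:=h(D_0)$ and $s(D_0)$ are $O(m^{1/2})$.

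By Lemma 2.2(3), we may choose a generator $z_i$ of $L_{q_i}$ such that
$$\langle z_i,x\rangle_{q_i}=\theta_i(x(\mathrm{Fr}_i))\qquad\text{for }x\in H^1_{\rm ur}(\mathbb Q_{q_i},\mathfrak g^*),\tag{2}$$
where $\theta_i$ is a nonzero linear form on $\mathfrak g^*/(g_i-1)\mathfrak g^*$ depending only on the type.

Let $\mathcal E$ be the event that $h(D_J)$ or $s(D_J)$ exceeds $2m^{2/3}$ for some $J$. Let $\mathcal E'$ be the event that some nonzero class in $H^1_{D_0^\perp}(\mathfrak g^*)$ is orthogonal to all the $z_i$.

**Lemma 5.2.** *The probability of $\mathcal E$ is tiny, and that of $\mathcal E'$ is small.*

*Proof.* Fix $J$, and add its primes one at a time. Suppose the current group has dimension $k$. Apply Lemmas 2.4(1) and 4.3 to each of its elements $c$, and average $\psi(\mathrm{loc}\,c)$ over $c$. This shows that the dimension rises with probability at most $\ell^{-k}$, up to an error of tiny expectation.

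To exceed $2m^{2/3}$, the dimension must rise at least $m^{2/3}-1$ times from a value at least $m^{2/3}$. There are at most $4^m$ choices for $J$ and the positions of these steps. So, up to a tiny error, $\mathcal E$ has probability at most $2\cdot4^m\ell^{-m^{2/3}(m^{2/3}-1)}$, which is tiny.

By the same two lemmas and (2), the probability of $\mathcal E'$ is at most $\ell^{d-m}$, up to a tiny error. ∎

The number of elements of $\mathrm{Def}_D(A)$ is always $e^{O(m)}$, and outside $\mathcal E$ it is $e^{o(m)}$. Therefore *an event of small probability makes a small contribution to the expected number of deformations*, even if each is given a weight $e^{o(m)}$.

### 5.2 Lifting Along a Small Extension

Let $B\to A$ be a surjection of coefficient rings whose kernel $\varpi\mathbb F_\ell$ has order $\ell$. Fix $J$. By $(*)$ and duality, $H^2(G_{S\cup J},\mathfrak g)$ embeds in the sum of the local groups. So each $\rho\in\mathrm{Full}_J(A)$ has a lift $\tilde\rho$ to $B$, of determinant $\chi$ and unramified outside $S\cup J$. We choose it as a function of $\rho$ and the coordinates in $J$.

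Suppose that $\rho$ is Steinberg on $U$. A lift $(1+\varpi c)\tilde\rho$ satisfies the local condition at $v$ exactly when $c$ lies in a certain coset $e_v+L_v$. For $i\in U$, Lemma 2.2 allows us to take $e_i$ unramified, with
$$\varpi\operatorname{tr}(e_i(\mathrm{Fr}_i)g_i)=\epsilon_i(\chi(\mathrm{Fr}_i)+1)-\operatorname{tr}\tilde\rho(\mathrm{Fr}_i).\tag{3}$$

By $(*)$ and Poitou–Tate duality, the map
$$H^1(G_{S\cup\{q\}},W)\to H^1(\mathbb Q_q,W)/H^1_{\rm ur}\qquad(W=\mathfrak g,\mathfrak g^*)\tag{4}$$
is surjective for every $q\notin S$. So we can choose a class $c_i\in H^1(G_{S\cup\{q_i\}},\mathfrak g)$, depending only on the $i$-th coordinate, whose restriction at $q_i$ lies in $z_i+H^1_{\rm ur}$.

Put $H=H^1(G_{S\cup J},\mathfrak g)$. Every lift of $\rho$ in $\mathrm{Def}_D(B)$ corresponds to a unique class
$$c=c^0+\sum_{i\in U}b_ic_i,\qquad c^0\in H,\quad b\in\mathbb F_\ell^U .$$
The lift ramifies at $i\in U$ if and only if $b_i\ne0$. Let $\Lambda(\rho,b)$ be the number of lifts with given $b$, and let $|b|$ be the number of nonzero entries of $b$.

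Put $Z_v=H^1(\mathbb Q_v,\mathfrak g)/L_v$ for $v\in S\cup J$, and $Z_i=(H^1_{\rm ur}\oplus L_{q_i})/L_{q_i}$ for $i\in U$. Let $Z$ be the sum of all these spaces. The Greenberg–Wiles formula and $(*)$ give $|Z|=|H|\,\ell^{|U|}$. By orthogonality of characters,
$$\Lambda(\rho,b)=\frac1{|Z|}\sum_{u\in \mathrm{Hom}(Z,\mathbb F_\ell)}\ \sum_{c^0\in H}\psi\Big(u\big(c^0+\textstyle\sum_i b_ic_i-e\big)\Big).\tag{5}$$

We call $u=(u_v)$ *unramified* if $u_j$ vanishes on $H^1_{\rm ur}(\mathbb Q_{q_j},\mathfrak g)$ for all $j\le m$. Write $\Lambda=\Lambda_0+\Lambda_1$, where $\Lambda_0$ is the contribution of the unramified $u$.

**Lemma 5.3.** *We have $|\Lambda_0(\rho,b)|\le\ell^{d-|U|}$. Outside $\mathcal E'$, we have $\sum_b\Lambda_0(\rho,b)=1$.*

*Proof.* An unramified $u$ has $u_i=0$ for $i\in U$, and it contributes only if it kills $H$. By Poitou–Tate duality it is then given by pairing with a unique class $c^*\in H^1(G_{S\cup J},\mathfrak g^*)$. This class is orthogonal to $L_v$ for $v\in S\cup J$, and it is unramified on $J$. So it lies in $H^1_{D_0^\perp}(\mathfrak g^*)$ and is orthogonal to $z_j$ for $j\in J$. There are at most $\ell^d$ such classes, which gives the bound.

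After summing over $b$, only the $u$ which also kill every $c_i$ remain. By reciprocity, $u(c_i)=-\langle z_i,c^*\rangle_{q_i}$. Outside $\mathcal E'$ this leaves only $u=0$, which contributes $1$. ∎

The terms $u_i(c_i)$ in (5) measure the behaviour of $c_i$ at its own ramified prime, and the Chebotarev theorem does not control them. The next lemma avoids the need to do so.

**Lemma 5.4.** *Uniformly in $J$ and in $b$ with $|b|\ge2$, we have*
$$\mathbf E\sum\nolimits_\rho^J\Lambda_1(\rho,b)\ll e^{O(m)}\eta^{1/2}.$$

*Proof.* Number the pairs $(\rho,c^0)\in\mathrm{Full}_J(A)\times H$ in a way that depends only on the coordinates in $J$. For $j\in J$, choose a basis of $Z_j$ that depends only on the $j$-th coordinate and begins with an unramified class. For $i\in U$, identify $Z_i$ with $\mathbb F_\ell$ by Lemma 2.2(2).

At the cost of a factor $e^{O(m)}$, we may fix the number of the pair $(\rho,c^0)$ and the components of $u$. As $u$ is not unramified, there is a $j$ such that $u_j$ is nonzero on $H^1_{\rm ur}$. As $|b|\ge2$, there is an $i\in U$ with $i\neq j$ and $b_i\ne0$.

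The term to be averaged is a product of the indicator functions that $\rho$ is Steinberg at the primes of $U$, the factors $\psi(u_v(c^0-e_v))$, and the factors $\psi(b_ku_v(c_k))$. Only the following can depend on both the $i$-th and the $j$-th coordinate:

(a) $\psi(b_iu_j(c_i))$;

(b) $\psi(b_ju_i(c_j))$, if $j\in U$;

(c) $\psi(u_i(c^0-e_i))$, times the indicator function that $\rho$ is Steinberg at $q_i$.

By (3), the product of (b) and (c) is an $i$-Frobenian function $F'$. It factors through the field $L'$ cut out by $\tilde\rho$, by $c^0$ and, if $j\in U$, by $c_j$. The group $\mathrm{Gal}(L'/K)$ has a $G_{\mathbb Q}$-stable filtration whose graded pieces are isomorphic to $\mathfrak g$ or to the trivial module.

We now rewrite (a). By (4) there is a class $c_j^*\in H^1(G_{S\cup\{q_j\}},\mathfrak g^*)$, depending only on the $j$-th coordinate, such that $u_j=\langle\,\cdot\,,c_j^*\rangle_{q_j}$ on unramified classes. It is ramified at $q_j$. By reciprocity and (2),
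$$u_j(c_i)=-\theta_i(c_j^*(\mathrm{Fr}_i))-\sum_{v\in S}\langle c_i,c_j^*\rangle_v .$$
Split the average according to the restrictions of $c_i$ at the places of $S$. There are $e^{O(m)}$ cases, each defined by a condition on the $i$-th coordinate. In each case the last sum depends only on the $j$-th coordinate. We are left with averages $\mathbf E[\alpha\beta F]$ as in Lemma 4.4, where
$$F(\sigma)=\psi\big(-b_i\theta_i(c_j^*(\sigma))\big)F'(\sigma).$$

It remains to check the orthogonality hypothesis. Let $L''\supset K$ be a finite Galois extension of $\mathbb Q$ unramified at $q_j$. Since $c_j^*$ is ramified at $q_j$, it maps $G_{L''}$ onto the irreducible module $\mathfrak g^*$. If it vanished on $G_{L'L''}$, then $\mathfrak g^*$ would be a quotient of a $G_{\mathbb Q}$-stable subgroup of $\mathrm{Gal}(L'/K)$. This is impossible, because $\mathfrak g^*$ is neither trivial nor isomorphic to $\mathfrak g$. Hence $c_j^*(G_{L'L''})=\mathfrak g^*$, and $F$ has mean zero on every coset of $G_{L'L''}$. ∎

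### 5.3 The Induction

*Proof of Proposition 5.1.* For $A=\mathbb F_\ell$ the proposition holds with $\gamma=1/3$. Assume it for $A$ and $\gamma$, and let $B\to A$ be as above. A full deformation to $B$ lifts a full deformation $\rho$ to $A$.

The $\rho$ with $|U^+|<\gamma m$ make a small contribution, since outside $\mathcal E$ each has $e^{o(m)}$ lifts. We consider from now on only those $J$ with $|U^+|\ge\gamma m$.

*Full lifts with $|b|\le1$.* Fix $J$ and $i\in U$, and condition on the coordinates in $J\cup\{i\}$. The lifts with $b$ supported on $\{i\}$ lie in $\mathrm{Def}_{D_{J\cup\{i\}}}(B)$. Outside an event of tiny probability, each $\rho$ has at most $\ell^{2m^{2/3}}$ lifts there.

By Lemmas 2.4(3) and 4.3, a given full lift is Steinberg at the other primes of $U$ with probability $|\mathfrak m_B|^{1-|U|}$, up to a tiny error. For $\rho$ itself this probability is $|\mathfrak m_A|^{1-|U|}$. So the expected number of these lifts is, up to a tiny error, at most
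$$\ell^{2m^{2/3}+1-|U|}\ \mathbf E\sum\nolimits_\rho^J1 .$$
The sum over $i$ and $J$ is small, by the induction hypothesis.

*Lifts with $|b|\ge2$.* These are all full. Indeed, a lift which is not full factors through a subring of $B$ mapping isomorphically to $A$, so it ramifies only where $\rho$ does.

By Lemma 5.4 we may count them with $\Lambda_0$ in place of $\Lambda$. By Lemma 5.3, outside $\mathcal E'$ we have
$$\sum_{|b|\ge2}\Lambda_0(\rho,b)=1+O(m\ell^{d-\gamma m}).$$
On $\mathcal E'$ the sum is at most $\ell^d$ in absolute value, so this event makes a small contribution. Summing over $\rho$ proves part 1 for $B$.

Finally, the proportion of vectors $b$ with fewer than $|U^+|/2\ell$ zeros in $U^+$ is small. By Lemmas 5.3 and 5.4 and the bound $d=o(m)$, the expected number of lifts with such a $b$ is small. This proves part 2 for $B$, with $\gamma/2\ell$ in place of $\gamma$. ∎

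## 6. Proof of Theorem B

We first describe $\mu_r$. In the model, let $e$ be the corank modulo $\ell$ of the matrix of linear terms of the $f_i$. Let $s$ be the corank of the alternating matrix modulo $\mathfrak m$. These are independent. As $n\to\infty$, their laws converge to the probability distributions
$$\ell^{-e^2}\prod_{i\ge1}(1-\ell^{-i})\prod_{i=1}^e(1-\ell^{-i})^{-2},\qquad \prod_{i\ge1}(1+\ell^{-i})^{-1}\prod_{i=1}^s\frac\ell{\ell^i-1}\quad(s\equiv r \bmod 2);\tag{6}$$
see [FW, BKLPR].

Given $e$ and $s$, we can eliminate $n-e$ variables and split off an invertible block of the matrix. What remains has a law independent of $n$:

- the ring is $\mathbb Z_\ell[[x_1,\dots,x_e]]/(f_1,\dots,f_e)$, with the $f_i$ Haar random in $(\ell)+(x_1,\dots,x_e)^2$;
- the module is the cokernel of a Haar random alternating $s\times s$ matrix with entries in the maximal ideal.

The measure $\mu_r$ is the mixture of these laws with the weights (6). In the same way, the cokernel of a uniform alternating $n\times n$ matrix over a coefficient ring $A$ has a limiting law $\nu_{A,r}$.

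We return to our boxes. Let $\rho\in\mathrm{Full}_J(A)$ and $i\in U^+$. Fix a vector of $A^2$ whose reduction is not in $(g_i-1)V$. If $\rho$ is Steinberg at $q_i$, we take for $u_{q_i}$ the unramified class with this value at $\mathrm{Fr}_i$. A class in $H^1(\mathbb Q,T_N)$ which is unramified at $q_i$ then has a coordinate $\mathrm{loc}_i\in N$.

**Lemma 6.1.** *Let $\rho$ and a submodule $C\subset H^1(\mathbb Q,T_{A^\vee})$ of order $e^{O(m)}$ be given as functions of the coordinates other than the $i$-th. Suppose that the classes in $C$ are unramified outside $S$ and the $q_k$ with $k\ne i$. Then for each $\phi\in\mathrm{Hom}_A(C,A^\vee)$, the conditional probability that $\rho$ is Steinberg at $q_i$ and $\mathrm{loc}_i|_C=\phi$ is $1/(|\mathfrak m_A|\,|C|)$, up to an error of tiny expectation.*

*Proof.* The characters of $\mathrm{Hom}_A(C,A^\vee)$ are the maps $\phi\mapsto\phi(c)(1)$ with $c\in C$. Each of them, multiplied by the Steinberg indicator, gives an $i$-Frobenian function. By Lemma 4.3 it suffices to compute its integral.

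For $c=0$ the integral is $1/|\mathfrak m_A|$, by Lemma 2.4(3). For $c\neq0$, translate $\sigma$ by a random element of $\ker\rho$. This preserves the Steinberg condition. By Lemma 2.4(4), it adds to $\mathrm{loc}_i\,c$ a uniform element of a nonzero submodule of $A^\vee$. Evaluation at $1$ is nontrivial on every such submodule, so the integral vanishes. ∎

**Proposition 6.2.** *For every coefficient ring $A$ and every finite $A$-module $N$,*
$$\mathbf E\,\#\{\pi:\mathbb T_D\twoheadrightarrow A\ :\ \mathcal S_D\otimes_\pi A\cong N\}\longrightarrow\nu_{A,r}(N).\tag{7}$$

*Proof.* We must count the full $\rho\in\mathrm{Def}_D(A)$ with $\mathcal S_D(\rho)\cong N$. By Proposition 5.1 and Lemma 5.2, we may assume that $|U^+|\ge\gamma m$ and $s(D_J)\le2m^{2/3}$.

Fix $J$, the coordinates in $J$, and $\rho\in\mathrm{Full}_J(A)$. Condition on $\rho$ being Steinberg on $U$. There are $e^{O(m)}$ choices of $J$ and $\rho$, so the errors from Lemma 6.1 are tiny in total, and we ignore them. By Lemma 3.3(1), the primes of $U$ of sign $-1$ do not affect the Selmer module. We add the primes of $U^+$ to the level one at a time.

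Apply Lemma 6.1 to the current residual Selmer group, embedded by means of $\mathbb F_\ell\subset A^\vee$. By Lemma 3.3(3), its dimension $s$ rises by one with probability $\ell^{-s}$, and otherwise falls by one. So while $s>0$ it falls with probability at least $4/5$. With probability $1-o(1)$, uniformly in our choices, it reaches $0$ within $|U^+|/2$ steps.

Let $Q$ be the level at which this first happens. Let $n\ge\gamma m/2$ be the number of remaining primes, and number them $1,\dots,n$. Then $n\equiv s(D)\equiv r\pmod 2$. By Proposition 3.4, $\mathcal S_D(\rho)$ is the cokernel of the alternating matrix $(a_{ji})$.

When the $j$-th of these primes is added, apply Lemma 6.1 to $C=\bigoplus_{i<j}A^\vee\kappa_i$. We have $\mathrm{Hom}_A(C,A^\vee)=A^{j-1}$, so the row $(a_{ji})_{i<j}$ is uniform given the earlier primes. Thus the matrix is uniform, and its cokernel is isomorphic to $N$ with probability $\nu_{A,r}(N)+o(1)$.

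We now sum over $J$ and $\rho$. The total weight tends to $1$, by Proposition 5.1. ∎

It remains to recover the distribution from the averages (7). The next lemma is in the spirit of the moment problem of Sawin and Wood [SW]. We give a direct proof.

**Lemma 6.3.** *Suppose that a sequence of random pairs $(R,\mathcal S)$ satisfies (7) for all $A$ and $N$. Then the probability that $(R/\mathfrak m^k,\mathcal S/\mathfrak m^k\mathcal S)$ is isomorphic to a given pair $(A,N)$ converges, and the limit does not depend on the sequence.*

*Proof.* We may assume $\mathfrak m_A^k=0$. For a surjection $\pi:R\to A$, let $I$ be the kernel of $R/\mathfrak m^k\to A$, and put $a(\pi)=\dim I/\mathfrak mI$. Up to a factor depending only on $(A,N)$, the probability in question is the expected number of $\pi$ with $\mathcal S\otimes_\pi A\cong N$ and $a(\pi)=0$.

For $a\ge1$, the Gaussian binomial coefficients satisfy
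$$\sum_{j=0}^{j_0}(-1)^j\ell^{\binom j2}\binom aj_\ell=(-1)^{j_0}\ell^{\binom{j_0+1}2}\binom{a-1}{j_0}_\ell .$$
For $a=0$ the left side is $1$. So these partial sums lie alternately above and below the indicator function of $a=0$.

The number $\binom{a(\pi)}j_\ell$ counts the quotients $B$ of $R/\mathfrak m^k$ which are extensions of $A$ by $\mathbb F_\ell^j$. Apply (7) to each such $B$, and sum over the finitely many $B$-modules $N'$ with $N'\otimes A\cong N$. This gives
$$\mathbf E\sum_{\pi:\ \mathcal S\otimes_\pi A\cong N}\binom{a(\pi)}j_\ell\longrightarrow\nu_{A,r}(N)\,w_j,\qquad w_j=\sum_B\frac1{|\mathrm{Aut}(B\to A)|},$$
where $B$ runs over the isomorphism classes of these extensions with $\mathfrak m_B^k=0$.

Let $x$ be the order of the finite group of $\mathbb Z_\ell$-algebra extensions of $A$ by $\mathbb F_\ell$. Then $w_j\le x^j/|\mathrm{GL}_j(\mathbb F_\ell)|$, so $\ell^{\binom j2}w_j$ is summable. The expected number of $\pi$ with $a(\pi)=0$ therefore converges to $\nu_{A,r}(N)\sum_j(-1)^j\ell^{\binom j2}w_j$. ∎

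*Proof of Theorem B.* The model satisfies (7). Indeed, there are $|\mathfrak m_A|^n$ local homomorphisms $\mathbb Z_\ell[[x_1,\dots,x_n]]\to A$, and a proportion $1-o(1)$ of them are surjective. Each surjection kills all the $f_i$ with probability $|\mathfrak m_A|^{-n}$, and it sends the random matrix to a uniform alternating matrix over $A$.

By Proposition 6.2 and Lemma 6.3, the pair $(\mathbb T_D,\mathcal S_D)$ has the same limit as the model along our sequence of boxes. The sequence was arbitrary, so the theorem follows from Lemma 4.2. The number of prime factors of $D$ is constant on a box, so its parity may be prescribed. ∎

## 7. Applications

### 7.1 Ranks

For the analytic statement we use the following case of Sweeting's converse theorem [Sw, Corollary C].

**Theorem 7.1 (Sweeting).** *Let $f$ be a non-CM weight two newform on $\Gamma_0(N)$. Suppose that $f$ is ordinary at a prime $\lambda\mid\ell$, with $\ell\nmid 6N$, and that its residual representation is absolutely irreducible. Let $K'$ be an imaginary quadratic field in which all primes dividing $\ell N$ split. If the $\lambda$-adic Selmer group of $f$ over $K'$ has rank one, then $L'(f/K',1)\neq0$.*

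*Proof of Theorem A.* The congruence for $r(D)$ follows from Lemma 3.3, and its equidistribution was noted in Section 4.2.

We claim that $R/\mathrm{Fit}_r(\mathcal S)$ is finite for $\mu_r$-almost every pair $(R,\mathcal S)$. A non-maximal prime ideal of $\mathbb Z_\ell[[x_1,\dots,x_e]]$ has infinite index, hence Haar measure zero. So $\ell,f_1,\dots,f_e$ is almost surely a system of parameters. In that case $R$ is finite and flat over $\mathbb Z_\ell$.

The ideal $\mathrm{Fit}_r(\mathcal S)$ contains a principal minor of even size $s-r$ of the alternating matrix. This minor is the square of a Pfaffian, so it is a nonzero polynomial in the entries. Modulo any minimal prime of $R$, the entries above the diagonal are independent and have no atoms. So the minor almost surely lies in no minimal prime. This proves the claim.

Given $\delta>0$, there is therefore a $k$ such that $\mathfrak m^k\subset\mathrm{Fit}_r(\mathcal S)$ with probability at least $1-\delta$. By Nakayama's lemma, this condition depends only on the pair modulo $\mathfrak m^{k+1}$. Theorem B now shows that $\mathbb T_D/\mathrm{Fit}_{r(D)}(\mathcal S_D)$ is finite for all $D$ in a set of density one.

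For such $D$, Proposition 3.2(2) shows that every $f\in\mathcal N(D)$ has Selmer corank at most $r(D)$. Equality holds by Proposition 3.2(3).

Suppose now that $E$, and hence $f$, is ordinary at $\ell$. Put $r=r(D)$. By Nekovář's parity theorem [Ne, Chapter 12], the root number of $f$ is $(-1)^r$. By [BFH] there is an imaginary quadratic field $K'$, split at all primes dividing $\ell DM$, such that the twist of $f$ by $K'$ has analytic rank $1-r$. By the theorems of Gross–Zagier and Kolyvagin–Logachev [GZ, KL], the twist has Selmer corank $1-r$.

Thus $f$ has Selmer rank one over $K'$. It is not a CM form, since its level is square-free. By Theorem 7.1, $L(f/K',s)$ has a simple zero at $s=1$, and so $\operatorname{ord}_{s=1}L(f,s)=r$. A second application of [GZ, KL] gives the rank of $A_f(\mathbb Q)$ and the finiteness of $Ш(A_f)$. ∎

### 7.2 Tate–Shafarevich Groups

*Proof of Theorem C.* Part 1 follows from Theorem B, Proposition 3.2(3) and (6).

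The ring $\mathbb T_D$ is reduced and flat over $\mathbb Z_\ell$. So $\mathcal N(D)$ has one element exactly when $\mathbb T_D=\mathbb Z_\ell$, that is, when $\mathfrak m=(\ell)+\mathfrak m^2$. In the model this is the event $e=0$, and part 2 follows from (6).

On this event, $\mathcal S$ has the limiting law of the cokernel of a Haar random alternating matrix over $\mathbb Z_\ell$ of size $n\equiv r\pmod 2$. By [BKLPR, Theorems 1.6 and 1.10], it is isomorphic to $\mathbb Z_\ell^r\oplus G$ with the probability stated in part 3.

Choose $k$ with $\ell^{k-1}G=0$. A finitely generated $\mathbb Z_\ell$-module whose rank is congruent to $r$ modulo $2$ is isomorphic to $\mathbb Z_\ell^r\oplus G$ if and only if this holds modulo $\ell^k$. So part 3 follows from Theorem B and Proposition 3.2. ∎

**Remark 7.2.** If $\ell$ is ordinary, Theorem A shows that the group $G$ in part 3 is $Ш(A_f)[\lambda^\infty]$, apart from a set of $D$ of density zero. Thus, in each of the analytic ranks zero and one, every finite symplectic $\ell$-group occurs as $Ш(A_f)[\lambda^\infty]$ for a quotient $A_f$ of $J^D(M)$, for a positive proportion of the discriminants $D$ in our family.

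## References

[ARS] A. Agashe, K. Ribet, W. Stein, *The modular degree, congruence primes, and multiplicity one*, in Number Theory, Analysis and Geometry, Springer, 2012.

[BD] M. Bertolini, H. Darmon, *Iwasawa's main conjecture for elliptic curves over anticyclotomic $\mathbb Z_p$-extensions*, Ann. of Math. 162 (2005).

[BKLPR] M. Bhargava, D. Kane, H. Lenstra, B. Poonen, E. Rains, *Modeling the distribution of ranks, Selmer groups, and Shafarevich–Tate groups of elliptic curves*, Camb. J. Math. 3 (2015).

[Bö] G. Böckle, *Presentations of universal deformation rings*, in $L$-functions and Galois Representations, Cambridge, 2007.

[Bo] N. Boston, appendix to B. Mazur, A. Wiles, *On $p$-adic analytic families of Galois representations*, Compositio Math. 59 (1986).

[Br] A. Brumer, *The rank of $J_0(N)$*, Astérisque 228 (1995).

[BFH] D. Bump, S. Friedberg, J. Hoffstein, *Nonvanishing theorems for $L$-functions of modular forms and their derivatives*, Invent. Math. 102 (1990).

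[CHT] L. Clozel, M. Harris, R. Taylor, *Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations*, Publ. Math. IHÉS 108 (2008).

[DDT] H. Darmon, F. Diamond, R. Taylor, *Fermat's Last Theorem*, in Current Developments in Mathematics, 1995.

[De] C. Delaunay, *Heuristics on Tate–Shafarevitch groups of elliptic curves defined over $\mathbb Q$*, Experiment. Math. 10 (2001).

[Fl] M. Flach, *A generalisation of the Cassels–Tate pairing*, J. Reine Angew. Math. 412 (1990).

[FW] E. Friedman, L. Washington, *On the distribution of divisor class groups of curves over a finite field*, in Théorie des nombres, de Gruyter, 1989.

[GZ] B. Gross, D. Zagier, *Heegner points and derivatives of $L$-series*, Invent. Math. 84 (1986).

[Ha] M. M. Hamidi, *On the comparison of the $D$-new modular degree and the Shimura degree of modular abelian varieties*, arXiv preprint, 2026.

[HB] D. R. Heath-Brown, *The size of Selmer groups for the congruent number problem, II*, Invent. Math. 118 (1994).

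[He] D. Helm, *On maps between modular Jacobians and Jacobians of Shimura curves*, Israel J. Math. 160 (2007).

[Ho] B. Howard, *Bipartite Euler systems*, J. Reine Angew. Math. 597 (2006).

[IS] H. Iwaniec, P. Sarnak, *The non-vanishing of central values of automorphic $L$-functions and Landau–Siegel zeros*, Israel J. Math. 120 (2000).

[KMR] Z. Klagsbrun, B. Mazur, K. Rubin, *A Markov model for Selmer ranks in families of twists*, Compositio Math. 150 (2014).

[KL] V. Kolyvagin, D. Logachev, *Finiteness of the Shafarevich–Tate group and the group of rational points for some modular abelian varieties*, Leningrad Math. J. 1 (1990).

[LO] J. Lagarias, A. Odlyzko, *Effective versions of the Chebotarev density theorem*, in Algebraic Number Fields, Academic Press, 1977.

[LL] B. Le Hung, C. Li, *Level raising mod 2 and arbitrary 2-Selmer ranks*, Compositio Math. 152 (2016).

[LS] R. Lemke Oliver, A. Smith, *Faithful Artin induction and the Chebotarev density theorem*, arXiv:2405.08383.

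[Mi] J. Milne, *Arithmetic Duality Theorems*, second edition, 2006.

[Ne] J. Nekovář, *Selmer complexes*, Astérisque 310 (2006).

[PR] B. Poonen, E. Rains, *Random maximal isotropic subspaces and Selmer groups*, J. Amer. Math. Soc. 25 (2012).

[Ra] R. Ramakrishna, *Deforming Galois representations and the conjectures of Serre and Fontaine–Mazur*, Ann. of Math. 156 (2002).

[Ray] A. Ray, *Selmer stability in families of congruent Galois representations*, arXiv:2505.03070.

[RW] A. Ray, T. Weston, *Arithmetic statistics for Galois deformation rings*, arXiv:2108.13480.

[SW] W. Sawin, M. M. Wood, *The moment problem for random objects in a category*, arXiv:2210.06279.

[Se] J.-P. Serre, *Abelian $\ell$-adic Representations and Elliptic Curves*, Benjamin, 1968.

[Sm] A. Smith, *The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I*, arXiv:2207.05674, and its sequel.

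[St] H. Stark, *Some effective cases of the Brauer–Siegel theorem*, Invent. Math. 23 (1974).

[Sw] N. Sweeting, *Kolyvagin's conjecture, bipartite Euler systems, and higher congruences of modular forms*, arXiv:2012.11771.

[Te] G. Tenenbaum, *Introduction to Analytic and Probabilistic Number Theory*, third edition, AMS, 2015.
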